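# Stable compact Ricci shrinkers need not be Einstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact shrinking Ricci solitons that are not Einstein and are strictly linearly stable for Perelman's $\nu$-entropy. They are local maxima of $\nu$ and attract all nearby Ricci flows. This disproves, in high dimensions, Cao's conjecture that stable compact shrinkers are Einstein.

## 1. Introduction

A compact shrinker is a closed manifold with $\mathrm{Ric}+\nabla^2f=g$. These metrics are the critical points of Perelman's entropy $\nu$. Put
$$L_f=-\Delta_f-2\mathrm{Rm},\qquad \mathcal V=\Big\{k:\ \mathrm{div}_fk=0,\ \int\langle k,\mathrm{Ric}\rangle e^{-f}=0\Big\}.$$
By the second variation formula [CHI, CZ1], the Hessian of $\nu$ vanishes on $g$ and on Lie derivatives of $g$. On the complement $\mathcal V$ it is a negative multiple of $\int\langle L_fk,k\rangle e^{-f}$. The shrinker is *linearly stable* if $L_f\ge0$ on $\mathcal V$, and *strictly stable* if $L_f>0$ there.

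Only stable shrinkers are expected to model generic singularities of Ricci flow. Cao conjectured in 2006 that a linearly stable compact shrinker "is necessarily Einstein, at least in dimension four" [CZ2, Conjecture 2].

The best previous results I know are the following.

* Stable Einstein examples exist. Cao and He [CH] studied the symmetric spaces.
* Hall and Murphy [HM] proved that compact Kähler shrinkers with $h^{1,1}>1$ are unstable.
* Buttsworth and Wood [BW] recently found an irreducible compact shrinker that is neither Einstein nor Kähler, by a computer-assisted proof in dimension eight.
* The *noncompact* Feldman–Ilmanen–Knopf shrinker is linearly stable (Naff–Ozuch [NO]) and dynamically stable (Kim–Ozuch [KO]).

To my knowledge, no compact non-Einstein shrinker was known to be linearly stable.

**Theorem 1.** *Let $p\equiv3\pmod4$ be a sufficiently large prime. In dimension $N=2(p-1)(2p+3)$ there are compact shrinkers $(M,g,f)$, of infinitely many homotopy types, with the following properties.*

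1. *$g$ is strictly stable and is not Einstein.*
2. *$g$ is a local maximum of $\nu$. Every volume-normalized Ricci flow starting $C^\infty$-close to $g$ converges, modulo diffeomorphisms, to a multiple of $g$.*
3. *The universal cover is irreducible and is not Kähler.*

The manifolds have nontrivial finite fundamental group, and the proof uses this. The conjecture remains open in dimension four and for simply connected manifolds.

**Method.** We divide a large product of three-spheres by a torus, first allowing irrational slopes. We find Einstein metrics on these quotients that lose stability through a single conformal direction as the slopes vary. A stable non-Einstein shrinker bifurcates from them. Finally we choose rational slopes for which the action is free.

The construction draws on the torus bundles of Wang–Ziller [WZ], Swann's twist [S], exchange of stability [CR], and the cubic term of $\nu$ studied in [K2, KS]. The free finite action is inspired by Auslander–Kuranishi [AK].

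We write $\Delta=\mathrm{tr}\nabla^2$ and $\Delta_L=\nabla^*\nabla+\cdots$ for the Lichnerowicz Laplacian. Einstein metrics are normalized by $\mathrm{Ric}=g$, so for them $L_f=L:=\Delta_L-2$. Lie derivatives are written $\mathfrak L$.

## 2. A bifurcation lemma

Let $T$ be a torus, $\Gamma$ a finite group, and let $T\rtimes\Gamma$ act on a closed connected manifold $Y$. "Invariant" refers to this group. Let $\mathfrak h\subset\mathfrak t$ be a $\Gamma$-invariant subspace acting locally freely.

An *$\mathfrak h$-metric* is an invariant inner product on $TY/\mathfrak h$, whose rank we call $N$ and assume is at least $3$. It defines Riemannian metrics on the local leaf spaces, and curvature refers to these. We integrate on $Y$ against the transverse volume times Lebesgue measure on $\mathfrak h$.

Invariant vector fields commute with $\mathfrak h$, so the divergence theorem holds for them. Transverse Laplacians become elliptic on $Y$ after adding the Casimir of $T$, which vanishes on invariant tensors. So the usual elliptic theory applies to invariant tensors.

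Call an Einstein $\mathfrak h$-metric $\hat g$ *marginal* if:

* the first nonzero eigenvalue of $-\Delta$ on invariant functions is $2$ and is simple, with eigenfunction $U$;
* on invariant tensors in $\mathcal V$ we have $L\geq0$, with kernel spanned by $k_U=U\hat g+\nabla^2U$.

**Lemma 2.** *(i) A marginal metric extends to a smooth family of Einstein $\mathfrak h'$-metrics, for $\Gamma$-invariant $\mathfrak h'$ near $\mathfrak h$.*

*(ii) Let $\lambda(\mathfrak h')$ be their first invariant eigenvalue. Suppose that $\int U^3\ne0$, and that $\lambda<2$ at points arbitrarily near $\mathfrak h$. Then, arbitrarily near $\mathfrak h$, there is a nonempty open set of $\mathfrak h'$ carrying a smooth family of non-Einstein shrinkers that are strictly stable on invariant tensors.*

*Proof.* Identify the bundles $TY/\mathfrak h'$ with a fixed invariant complement of $\mathfrak h$, and work on the fixed slice $\hat g+\mathcal V$. The slice stays transverse to scalings and Lie derivatives under small perturbations. So for functionals invariant under scaling and equivariant diffeomorphisms, critical points on the slice are critical points, and stability can be tested on the slice.

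(i) A null vector $k\in\mathcal V$ of the normalized Einstein–Hilbert Hessian satisfies $(\Delta+1)\mathrm{tr}\,k=0$. Hence $\mathrm{tr}\,k=0$ and $Lk=0$. Since $\mathrm{tr}\,k_U=(N-2)U$, we get $k=0$. The implicit function theorem applies.

(ii) The constrained critical point $(f,\tau)=(\mathrm{const},\frac12)$ of Perelman's $\mathcal W$ is nondegenerate, so it continues to nearby metrics. Let $\nu$ be its critical value. The variation formulas of [CZ1] use only the Euler–Lagrange equations and integration by parts, so they hold for this $\nu$.

Lyapunov–Schmidt reduction gives a function $\tilde\nu(\mathfrak h',s)$. Here $s$ is the coordinate along $k_U$, with $s=0$ at the Einstein metric. The Hessian is negative definite in the eliminated directions.

Since $k_U$ is a null vector, $\partial_s^3\tilde\nu(\mathfrak h,0)$ can be computed along $e^{sU}\hat g$. On this curve [CZ1] gives $\dot f=\frac{N-2}2U$ and $\dot\tau=0$. Inserting these first-order values in $\mathcal W$ computes $\nu$ up to $O(s^4)$. With $\langle\cdot\rangle$ denoting averages, the result is, up to an additive constant,
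$$\frac{\frac N2-\frac{N-2}4s^2\langle U^2\rangle+\frac{N-2}2\langle sUe^{sU}\rangle}{\langle e^{sU}\rangle}+\log\langle e^{sU}\rangle=\frac N2+\frac{N-2}6\langle U^3\rangle s^3+O(s^4).$$
So $\partial_s^3\tilde\nu\neq0$.

If $\lambda<2$, then $(\lambda-1)U\hat g+\nabla^2U$ is a divergence-free eigentensor of $L$ with eigenvalue $\lambda-2$. Thus $\partial_s^2\tilde\nu(\mathfrak h',0)>0$. For $\mathfrak h'$ close to $\mathfrak h$, the function $\tilde\nu(\mathfrak h',\cdot)$ therefore has a nondegenerate local maximum at a small $s\ne0$.

This is a strictly stable shrinker. Its potential is nonconstant, because $\partial_sf$ is close to $\frac{N-2}2U$. Nondegeneracy makes it persist for nearby $\mathfrak h'$. ∎

## 3. The torus actions and the proof of Theorem 1

Put $q=(p-1)/2$ and $m=4q$, and let $r$ have order $q$ modulo $p^3$. Define
$$\Gamma=\langle\alpha,\beta\mid\alpha^p=\beta^m=1,\ \beta\alpha\beta^{-1}=\alpha^r\rangle,\qquad n=|\Gamma|=pm .$$
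Then $\Gamma=\Gamma'\times\langle\sigma\rangle$, where $\Gamma'=\langle\alpha,\beta^4\rangle$ and $\sigma=\beta^q$ has order four. We call the elements $a\in\Gamma$ *sites*. A site in $\Gamma'\sigma^j$ is *even* or *odd* according to $j$. The group $\Gamma$ acts on sites by left multiplication.

Let $W\subset\mathbb R^\Gamma$ be spanned by the indicator functions of the left cosets of $\langle\alpha\rangle$ and of $\langle\beta^4\rangle$. The orthogonal projection onto $W$ is
$$\Pi_{ab}=\Big(\tfrac1p1_{\langle\alpha\rangle}+\tfrac1q1_{\langle\beta^4\rangle}-\tfrac1{pq}1_{\Gamma'}\Big)(a^{-1}b).$$
Our small parameter is $\kappa=3/p$. We have
$$\Pi_{aa}=\sum_b\Pi_{ab}^2=\kappa,\qquad|\Pi_{ab}|\le\kappa,\qquad\sum_b|\Pi_{ab}|\le3 .$$

The irreducible representations of $\Gamma$ are $4q$ characters, trivial on $\alpha$, and eight representations of dimension $q$. Each of the latter has a one-dimensional $\beta^4$-fixed space. So $W_{\mathbb C}$ contains every irreducible representation exactly once, and $W^\perp_{\mathbb C}$ contains every $q$-dimensional one. In particular $\dim W=12q$.

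Let $Y=(S^3)^\Gamma$, with the standard action of $T=(\mathbb R/\mathbb Z)^\Gamma\times(\mathbb R/\mathbb Z)^\Gamma$. Use Euler angles
$$(z_a,w_a)=\big(\cos\tfrac{\theta_a}2\,e^{i(\psi_a+\varphi_a)/2},\ \sin\tfrac{\theta_a}2\,e^{i(\psi_a-\varphi_a)/2}\big).$$
For a small matrix $D$ put $E_b=\partial_{\psi_b}-\sum_aD_{ab}\partial_{\varphi_a}$, and define
$$\mathfrak h_D^+=\mathrm{span}(E_b),\qquad\mathfrak h_D=\Big\{\sum x_bE_b:x\perp W\Big\}.$$
Both act locally freely. The rank of $TY/\mathfrak h_D$ is $2n+12q=N$. Unless stated otherwise,
$$D=d(\sigma-\sigma^{-1})+\delta I,$$
where $\sigma$ is viewed as a permutation matrix.

**Proposition 3.** *For large $p$ there are small $d,\delta$ such that $\mathfrak h_D$ carries a marginal Einstein metric satisfying the hypotheses of Lemma 2(ii).*

This is proved in Sections 4–8.

*Proof of Theorem 1.* Lemma 2 gives an open set $\mathcal U$ of $\Gamma$-invariant subspaces, each isomorphic to $W^\perp$, that carry non-Einstein shrinkers strictly stable on invariant tensors.

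**Step 1: high frequencies.** Shrink $\mathcal U$ so that the curvature and the $C^1$ norms of the generators of $T$ are uniformly bounded. If a tensor $k$ transforms under $T$ by a character $\chi$, then $|\chi||k|\le C(|\nabla k|+|k|)$ pointwise. So there is $Q$ such that $L_f>0$ on such tensors whenever $|\chi|>Q$.

**Step 2: a finite group.** Let $\Lambda=\mathbb Z^\Gamma\cap W^\perp$. An equivariant homomorphism $\Psi:\Lambda\to\mathbb Z^\Gamma\oplus\mathbb Z^\Gamma$ defines a subtorus $T_\Psi=\Psi(\Lambda\otimes\mathbb R/\mathbb Z)$. Let $\Psi_0(x)=(x,x)$ and $T_0=T_{\Psi_0}$. Then $T_0$ lies in the Hopf torus $\{(x,x)\}$, which acts freely.

Choose distinct primes $\ell_1,\ell_2>3Q+2p$. For $i=1,2$ put
$$Z_i=\{(x,ix)\in T:\ \ell_ix=0,\ x\text{ is constant on }\langle\alpha\rangle\text{-cosets}\}.$$
Let $\hat\alpha$ be $\alpha$ composed with the Hopf translation equal to $r^{-j}/p^3$ on $\beta^j\langle\alpha\rangle$. Let $\hat\beta$ be $\beta$ composed with the constant Hopf translation $1/(nm^2)$. Then $\hat\beta\hat\alpha\hat\beta^{-1}=\hat\alpha^r$. The group $\mathcal G=Z_1Z_2\langle\hat\alpha,\hat\beta\rangle$ is finite and maps onto $\Gamma$.

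We claim that $T_0\mathcal G$ acts freely. Otherwise an element $\gamma$ of prime order $\ell$ has a fixed point.

Suppose $\gamma\in T$. If $\ell\ne\ell_2$, then $\gamma$ is in the Hopf torus, which is impossible. If $\ell=\ell_2$, then $\gamma=(y+x,y+2x)$ with $(y,y)\in T_0$ and $(x,2x)\in Z_2$. A fixed point forces $y_a\in\{-x_a,-2x_a\}$ for every $a$. Summing over an $\langle\alpha\rangle$-coset gives $jx_a=0$ for some $p\le j\le2p$. Hence $x=y=0$, a contradiction.

Suppose $\gamma\notin T$, so that $\ell\mid n$. Write $\gamma\in T_0Z_1Z_2\hat\alpha^i\hat\beta^j$. The sum of the first $n$ torus coordinates is a homomorphism on $T\rtimes\Gamma$. It kills $T_0$ and $\hat\alpha$, and sends $\hat\beta$ to $1/m^2$. So $m^2\mid\ell j$, and hence $m\mid j$. It follows that $\ell=p$ and $p\nmid i$. Now sum only over the sites in $\langle\alpha\rangle$. This homomorphism on $T\rtimes\langle\alpha\rangle$ sends $\gamma$ to $i/p^2$ plus an element of order prime to $p$. That contradicts $\gamma^p=1$.

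**Step 3: a free torus.** For $I\subset\Gamma$, let $\Psi_I:\Lambda\to\mathbb Z^\Gamma$ use the first component of $\Psi$ on $I$ and the second off $I$. If every $\Psi_I$ is injective modulo every prime, then $\Lambda\otimes\mathbb R/\mathbb Z$ acts freely through $\Psi$. This holds for $\Psi_0$.

We first show that the complex equivariant $\Psi$ for which $\Psi_I$ is not injective form a set of codimension at least two. Otherwise this set contains an irreducible hypersurface $\{\phi=0\}$. Consider equivariant maps $\tilde\Psi$ defined on all of $\mathbb C^\Gamma$. Then $\phi(\tilde\Psi|_{W^\perp})$ is an irreducible factor of the nonzero polynomial $\det\tilde\Psi_I$.

It is therefore semi-invariant under the connected group $\mathrm{Aut}_\Gamma(\mathbb C^\Gamma)=\prod_\rho GL(\dim\rho)$, with some character $\prod\det_\rho^{j_\rho}$. Rescaling the copy of $\rho$ inside $W_{\mathbb C}$ does not change it, so every $j_\rho=0$. Then $\phi$ is invariant under scalars and hence constant, a contradiction.

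So for generic $\Psi_1$, the complex line $\Psi_0+s\Psi_1$ misses all these sets. Choose such a $\Psi_1$ integral, with image in $\mathcal U$. We can also require $\chi\circ\Psi_1\neq0$ for each character $|\chi|\le Q$ that is not constant on $\langle\alpha\rangle$-cosets.

For each $I$, the maximal minors of $(\Psi_0+s\Psi_1)_I$ have no common root. The ideal they generate in $\mathbb Z[s]$ thus contains an integer $e_I\ne0$. Let $\Psi=\Psi_0+s\Psi_1$, with $s$ a large multiple of $|\mathcal G|\prod e_I$. Modulo a prime dividing $e_I$ we have $\Psi\equiv\Psi_0$. Modulo any other prime some minor is nonzero. So $T_\Psi$ acts freely, and its Lie algebra lies in $\mathcal U$.

The group $T_\Psi\mathcal G$ also acts freely. Suppose $y\gamma$ has a fixed point, with $y\in T_\Psi$ and $\gamma\in\mathcal G$. After conjugating by $T_\Psi$ we may assume that $y$ commutes with $\gamma$. Then $y^{|\mathcal G|}$ has a fixed point, so it is trivial. Since $\Psi\equiv\Psi_0$ modulo $|\mathcal G|$, we get $y\in T_0$, and Step 2 applies.

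**Step 4: conclusion.** The shrinker descends to the closed manifold $M=Y/T_\Psi\mathcal G$, whose universal cover is $Y/T_\Psi$.

No character $\chi=(\chi^1,\chi^2)$ with $0<|\chi|\le Q$ is trivial on $T_\Psi Z_1Z_2$. Indeed, for large $s$ it would be constant on $\langle\alpha\rangle$-cosets. Then $\chi^1+i\chi^2\equiv0\pmod{\ell_i}$ for $i=1,2$, which forces $\chi=0$.

Lift $k\in\mathcal V$ from $M$ and decompose it under $T$. The trivial component is an invariant element of $\mathcal V$, and Step 1 covers all the others. This proves (1). Since $Z_1\subset\pi_1(M)$, letting $\ell_1\to\infty$ gives infinitely many homotopy types.

Kröncke [K1, Theorems 1.1 and 1.3] proved that a linearly stable compact shrinker with $\ker L_f\cap\mathcal V=0$ is a local maximum of $\nu$. He also proved that nearby normalized flows then converge, modulo diffeomorphisms, to nearby shrinkers. Our critical point is nondegenerate, so it is isolated modulo scaling and diffeomorphisms. This proves (2).

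The simply connected cover has the nowhere vanishing Killing field $\sum E_b$. On a compact simply connected Kähler manifold every Killing field is Hamiltonian and has a zero. So the cover is not Kähler.

If it had several de Rham factors, we could write $f=\sum f_i+\mathrm{const}$ with $\Delta_ff_i=-2f_i$. Since $\mathrm{div}_f\mathrm{Ric}=0$ and $L_f\mathrm{Ric}=-2\mathrm{Ric}$ [CZ1], the tensor $\sum_{i\ne j}f_i\mathrm{Ric}_j$ would descend to a nonzero element of $\ker L_f\cap\mathcal V$. This proves (3). ∎

## 4. The equations

Let $(B,\bar g)=(S^2)^\Gamma$ be the product of unit spheres, with connection $\bar\nabla$. On factor $a$ let $\bar g_a$ be the metric, $\omega_a$ the area form, $u_a=\cos\theta_a$ and $\xi_a=\partial_{\varphi_a}$. Put
$$\mathsf u=\mathrm{diag}(u_a),\qquad U_0=\sum u_a,\qquad V_0=\bar\nabla U_0,\qquad k_0=\sum u_a\bar g_a=-\tfrac12\mathfrak L_{V_0}\bar g.$$

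The Hopf connection forms $\eta_a=d\psi_a+u_ad\varphi_a$ satisfy $\eta_a(E_b)=(I-\mathsf uD)_{ab}$. Horizontal lifting identifies $T$-invariant tensors transverse to $\mathfrak h_D^+$ with rotation-invariant tensors on $B$. The bracket of invariant fields becomes
$$[X,X']_D=[X,X']+\sum_a(D\Phi)_a(X,X')\,\xi_a,\qquad\Phi=(I-\mathsf uD)^{-1}\omega. \tag{1}$$
For a metric $g=\bar g+h$, we compute $\nabla$, $\mathrm{Ric}_D$, $d_D$ and Lie derivatives with this bracket. Let $V=-\mathrm{tr}_g(\nabla-\bar\nabla)$ be the DeTurck field, and set
$$\mathcal F^\flat(D,h)=2\mathrm{Ric}_D(g)+\mathfrak L_Vg-2g.$$

Every $\mathfrak h_D$-metric has the form
$$\hat g=g+G(\varpi,\varpi),\qquad\varpi=\sqrt2\,\Pi(I-\mathsf uD)^{-1}\eta+A,\qquad G=\Pi+Z.$$
Here $A$ is a $W$-valued one-form on $B$, and $Z$ is a function with values in $S^2W$. The curvature of $\varpi$ is $F=-\sqrt2\,\Pi\Phi+d_DA$.

Let $\rho=\frac12\log\det_WG$. Let $\hat V$ have horizontal part $V+\nabla\rho$ and vertical part $-g^{jk}\bar\nabla_jA_k$. On invariant functions,
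$$\Delta_{\hat g}=g^{ij}\bar\nabla_i\bar\nabla_j+\hat V. \tag{2}$$

For $v=(h,A,Z)$ and an auxiliary parameter $\varepsilon$, define $\mathcal F(d,\delta,\varepsilon,v)$ by
$$\begin{aligned}
\mathcal F_h&=\mathcal F^\flat(D,h)-\tfrac\varepsilon\kappa S,\qquad S_{ij}=G(F_{ik},F_j{}^k)+\tfrac12\mathrm{tr}(G^{-1}\nabla_iG\,G^{-1}\nabla_jG),\\
(\mathcal F_A)_i&=G^{-1}\nabla^j(GF_{ij})-V^jF_{ij}-\nabla_i(g^{jk}\bar\nabla_jA_k),\\
\mathcal F_Z&=-g^{ij}\bar\nabla_i\bar\nabla_jG+\nabla^iG\,G^{-1}\nabla_iG+\tfrac12GF_{ij}\otimes GF^{ij}-2G .
\end{aligned}\tag{3}$$
We identify triples with symmetric tensors as variations of $\hat g$. The standard Ricci formulas for abelian principal bundles (see [L, §4]) then say that
$$\mathcal F=2(\mathrm{Ric}(\hat g)-\hat g)+\mathfrak L_{\hat V}\hat g\qquad\text{when }\varepsilon=\kappa.$$

**Symmetries.** Let $J_a$ negate $\varphi_a$ and $\psi_a$. It negates row $a$ and column $a$ of $D$, leaving $D_{aa}$ fixed. We use three symmetries of (3).

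* $J=\prod_aJ_a$ preserves $(d,\delta)$.
* $J'=\prod_{a\text{ odd}}J_a$ sends $(d,\delta)$ to $(-d,\delta)$.
* $R$ sends $(\theta,\varphi,\psi)$ to $(\pi-\theta,-\varphi,\psi)$ at even sites and to $(\pi-\theta,\varphi,-\psi)$ at odd sites. It sends $(d,\delta)$ to $(d,-\delta)$ and negates every $u_a$.

They act on $W$ because $W$ is the sum of its even and odd parts. Both $J'$ and $R$ normalize the group generated by $T$, $\Gamma$ and $J$.

**Lemma 4.** *Suppose an Einstein metric and a vector field $X$ are invariant under $T$ and $J$, and $\Delta X+X=0$. Then $X=\nabla\phi$ with $\Delta\phi=-2\phi$.*

*Proof.* The function $\phi=-\frac12\mathrm{div}X$ satisfies this equation, and $X-\nabla\phi$ is Killing by Bochner's formula. Its flow induces isometries of the Riemannian cube $Y/T$. These fix a vertex and its edges, so they are trivial. Hence $X-\nabla\phi$ is tangent to the $T$-orbits. But $J$ negates $T$-invariant fields tangent to the orbits. ∎

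## 5. Computations without the fibre $W$

In this section $n$ is fixed, and tensors are $T$-invariant but need not be $\Gamma$-invariant.

The linearization of $\mathcal F^\flat$ at zero is $\Delta_L-2$ on $B$. By separation of variables its spectrum lies in $\{-2,0\}\cup[2,\infty)$. The $(-2)$-eigenspace is spanned by the $\bar g_a$, and the kernel is
$$K=\Big\{t=\sum_{a,b}t_{ab}\,u_a\bar g_b\Big\}.$$
Each $J_a$ fixes $K$, while $R$ acts on it by $-1$.

Suppose $D$ is small and has entries only between sites of opposite parity. The implicit function theorem gives a unique small $J,R$-invariant solution $g(D)$ of $\mathcal F^\flat=0$, analytic in $D$. The Bianchi identity gives $\Delta V+\mathrm{Ric}(V)=0$. By Lemma 4, this operator is injective on $J,R$-invariant fields at $D=0$, and hence nearby. So $V=0$ and $g(D)$ is Einstein.

To expand $g(D)$, first take $h=0$. The metric is then $\sum d\theta_a^2+|\mathsf E\,d\varphi'|^2$, where
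$$\varphi'=\varphi+D\psi,\qquad \mathsf E=\mathrm{diag}(\sin\theta_a)(I-D\mathsf u)^{-1}.$$
The matrix $M_b=(\partial_{\theta_b}\mathsf E)\mathsf E^{-1}$ has a single nonzero column,
$$(M_b)_{ab}=\delta_{ab}\cot\theta_b-\sin\theta_a\big((I-D\mathsf u)^{-1}D\big)_{ab}.$$
Let $N_b$ be its symmetric part. The Ricci tensor has no mixed terms. On the $\theta$-directions and in the orthonormal orbit frame it is, respectively,
$$-\partial_{\theta_a}\mathrm{tr}M_b-\mathrm{tr}(N_aN_b),\qquad-\sum_b\big(\partial_{\theta_b}N_b+(\mathrm{tr}M_b)N_b+[N_b,M_b]\big).\tag{4}$$
For $D=\delta I$ this gives $\mathrm{Ric}=\bar g+3\delta k_0+O(\delta^2)$. The volume factor is $\det(I-D\mathsf u)^{-1}$. Hence, at the origin,
$$\partial_\delta V=V_0,\qquad\partial_\delta\mathcal F^\flat=4k_0.\tag{5}$$

**Lemma 5.** *Take two spheres, with $D_{12}=-D_{21}=d$ and zero diagonal. For $g(D)$, the eigenfunctions near $u_1\pm u_2$ have eigenvalues*
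$$\lambda_\pm=2+\big(\tfrac4{15}\mp\tfrac43\big)d^2+O(d^3).$$
*There is a divergence-free eigentensor $k_-$ of $\Delta_L$ near $\bar g_1-\bar g_2$, with eigenvalue $\frac83d^2+O(d^3)$.*

*Proof.* Put $w=u_1u_2$, and let $(a,b)$ run over $(1,2)$ and $(2,1)$. Formula (4) gives
$$\mathrm{Ric}_D(\bar g)-\bar g=\frac{d^2}2\Big[\sum_{(a,b)}\big(\xi_a\otimes\xi_a-(1-u_a^2)\bar g_b\big)-3(w\bar g-\bar\nabla^2w)\Big]+O(d^3).$$
Set
$$\phi_a=\tfrac12u_a^2-\tfrac14(1+u_b^2)+\tfrac32w.$$
The linearization of $\mathrm{Ric}-g$ at $\bar g$, applied to $\sum\phi_a\bar g_a$, is
$$\sum_a\big(-\tfrac12\bar\Delta\phi_a-\phi_a\big)\bar g_a+\bar\nabla^2\big(\tfrac14(u_1^2+u_2^2)-\tfrac32w\big).$$
Since $\bar\nabla^2u_a^2=2(1-2u_a^2)\bar g_a-2\xi_a\otimes\xi_a$, this cancels the error above. The space $K$ contains no nonzero transverse traceless tensor when there are two spheres. So, up to a diffeomorphism,
$$g(D)=\sum(1+d^2\phi_a)\bar g_a+O(d^3).$$

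Its volume factor is $1+d^2(\phi_1+\phi_2-w)+O(d^3)$. For $u=u_1\pm u_2$, the $d^2$-coefficient of the eigenvalue is therefore
$$\frac{\big\langle(\phi_1+\phi_2-w)(|\bar\nabla u|^2-2u^2)-\sum\phi_a(1-u_a^2)\big\rangle}{\langle u^2\rangle}
=\frac32\Big(-\frac2{15}\mp\frac89+\frac{14}{45}\Big)=\frac4{15}\mp\frac43 .$$
Here the $u_a$ are independent and uniform on $[-1,1]$. The expression is symmetric in the two sites, so $u_1\pm u_2$ diagonalize the perturbation.

Now let $k=\bar g_1-\bar g_2$. By (1) and Koszul's formula, the only components of $\nabla k$ of order $d$ are
$$\nabla_Xk(X',X'')=\pm d\,\omega_b(X,X')\langle\xi_a,X''\rangle$$
and their transposes in $X',X''$. So $\mathrm{div}\,k$ and the symmetrization of $\nabla k$ are $O(d^2)$, and $\langle|\nabla k|^2\rangle=\frac{16}3d^2+O(d^3)$.

The identity $\mathrm{Ric}_D=\bar g+O(d^2)$ holds for all constant rescalings of the two spheres. Differentiating it gives $\Delta_Lk=O(d^2)$. So the Rayleigh quotient of $k$ computes the eigenvalue to second order. Integration by parts gives
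$$\int\langle\Delta_Lk,k\rangle=\int|\nabla k|^2+2|\mathrm{div}\,k|^2-2\nabla_ik_{jl}\nabla_jk_{il}=2\int|\nabla k|^2+O(d^3).$$
Dividing by $|k|^2=4+O(d^2)$ gives $\frac83d^2$. Finally, $\mathrm{div}\,k_-$ is a Hodge eigenform with eigenvalue less than $1$, so it vanishes by Bochner's formula. ∎

## 6. Estimates uniform in the dimension

From now on, $C$ and all $O(\cdot)$ constants are independent of $p$.

### Norms

Lift a function on $B$ to $SO(3)^\Gamma$ and expand it in irreducible representations as $\phi=\sum_\ell\mathrm{tr}(\phi_\ell\pi_\ell)$. Put $\lambda_\ell=\sum_a\ell_a(\ell_a+1)$, and
$$|\phi|_0=\sum\|\phi_\ell\|_{\rm trace},\qquad|\phi|_2=\sum(1+\lambda_\ell)\|\phi_\ell\|_{\rm trace}.$$
The first is the Fourier algebra norm. It dominates the sup norm and is submultiplicative [E].

Using $TS^2\subset\mathbb R^3$ and $W\subset\mathbb R^\Gamma$, write an invariant tensor $\Xi$ as an array of functions. Each index carries a site. For $s=0,2$ define
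$$\|\Xi\|_s=\frac1n\sum_{\text{all entries}}|\Xi_{i_1\dots i_j}|_s .$$
This includes functions, for which $j=0$. Let $\mathcal X^s$ be the resulting space of invariant triples $(h,A,Z)$. We need four facts.

**(N1)** If $\Xi$ and $\Xi'$ are contracted along at least one pair of indices, the result has norm at most $\|\Xi\|_0\|\Xi'\|_0$.

Indeed, by transitivity of $\Gamma$, the sum of the entries of $\Xi'$ with the site of one index fixed equals $\|\Xi'\|_0$.

**(N2)** If they are contracted along a $W$-index and at least one other index, the bound improves by a factor $\kappa$.

Indeed, $\Xi'=\Pi\Xi'$ in the $W$-index. So each entry is at most $\kappa$ times the sum over that index, and we apply (N1) to the other contraction.

**(N3)** We have $\|\bar\nabla\Xi\|_0\le C\|\Xi\|_2$, and $\|k^{ij}\bar\nabla_i\bar\nabla_j\Xi\|_0\le C\|k\|_0\|\Xi\|_2$.

A rotation field at site $a$ multiplies the norm of mode $\ell$ by at most $\ell_a$. Covariant derivatives are combinations of these fields with single-site polynomial coefficients, plus one bounded term per index. Now use $\sum\ell_a\le\lambda_\ell$ and the Schur bound $\sum|k^{ab}|_0\ell_a\ell_b\le\|k\|_0\sum\ell_a^2$.

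**(N4)** On tensors with at most two tangent indices, a multiplier $\mu(\Delta_L)$ has norm at most $C\sup|\mu|$. From $\|\cdot\|_0$ to $\|\cdot\|_2$ its norm is at most $C\sup(1+\lambda)|\mu(\lambda)|$. The suprema are over the spectrum.

Indeed, $\Delta_L$ is the Casimir of $SO(3)^\Gamma$ acting on functions and tangent indices together. Fix the sites of the indices. Then mode $\ell$ splits into at most nine types $\ell'$, each with $1+\lambda_{\ell'}$ comparable to $1+\lambda_\ell$. The projections compose the coefficient matrix with orthogonal projections of $\pi_\ell\otimes\mathbb C^9$, so they are uniformly bounded in trace norm.

### The nonlinear map

The tensors $\bar g$, $\overline{\mathrm{Rm}}$, $\Pi$, $\xi$, $\Phi$ and their first derivatives have bounded norm. For $\Phi$, note that $D$ is block diagonal with $4\times4$ blocks. By (N1), $g^{-1}$ and $G^{-1}$ are given by convergent Neumann series.

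Insert Koszul's formula for (1) into (3). The usual DeTurck cancellation leaves $-g^{ij}\bar\nabla_i\bar\nabla_jv$ as the only second-order term. Every other term is a connected contraction of the tensors just listed with $g^{\pm1}$, $G^{\pm1}$, $A$ and $\bar\nabla v$. The number of terms is independent of $p$. By (N2), $S$ and $\nabla\rho$ are $O(\kappa)$.

Hence **$\mathcal F:\mathbb C^3\times\mathcal X^2\to\mathcal X^0$ is holomorphic and bounded by $C$ on a ball of radius $1/C$**, and $\mathcal F(0)=0$.

At the origin, the $h$-row of $\partial_v\mathcal F$ is $(\Delta_L-2,0,0)$. The $(A,Z)$ block has diagonal entries $\Delta_L\ge2$ on one-forms and $-\bar\Delta+2$. It is triangular up to the term $\bar\nabla^jZ\,F_{ij}$, which is $O(\kappa)$ by (N2). So by (N4), the resolvent $\mathcal X^0\to\mathcal X^2$ is bounded by $C$ on
$$\{\mathrm{Re}\,z\le1,\ |z|\ge\tfrac12,\ |z+2|\ge\tfrac12\}.\tag{6}$$
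The spectral subspace near $-2$ is one-dimensional. The one near $0$ is the kernel, and it projects isomorphically onto $K$.

From here on $K$ denotes its $\Gamma$-invariant part, where $t_{ab}=t(a^{-1}b)$. On $K$ our norms are fixed multiples of the $\ell^1(\Gamma)$ norm.

### The Einstein metrics

Set $\delta=0$. On $J,R$-invariant triples the linearization has a uniformly bounded inverse. The implicit function theorem gives a bounded holomorphic solution $v(d,\varepsilon)$ for $|d|,|\varepsilon|<1/C$. For real parameters it is smooth, by elliptic regularity.

At $\varepsilon=0$, its first component gives the metric $g(D)$ of Section 5. At $(d,\varepsilon)=(0,\kappa)$, uniqueness shows that it is the homogeneous Einstein metric
$$g=(1+\kappa)^{-1}\bar g,\qquad A=0,\qquad G=(1+\kappa)^{-2}\Pi.\tag{7}$$
The first invariant eigenvalue of this metric is $2+2\kappa$.

For $\varepsilon=\kappa$, the Bianchi identity and Lemma 4 give $\hat V=0$ for $d$ near $0$. By analyticity, $\hat V=0$ for all $|d|<1/C$. So **$v(d,\kappa)$ is an Einstein metric** for all real $|d|<1/C$.

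### The effective operator

Let $\mathcal L=\partial_v\mathcal F$ at $v(d,\varepsilon)$. After decreasing the radius $1/C$, its resolvent is still bounded on (6). Let $P$ be its Riesz projection for $|z|<\frac12$. Let $P_0$ take the $K$-component of the first entry of a triple.

Then $P_0$ maps $\mathrm{ran}\,P$ isomorphically onto $K$, with uniformly bounded inverse $t\mapsto t^\sharp$. Define
$$H(d,\varepsilon)t=P_0\mathcal Lt^\sharp .$$

Similarly, $-g^{ij}\bar\nabla_i\bar\nabla_j$ has a simple eigenvalue $\lambda(d,\varepsilon)$ near $2$ on invariant functions, with eigenfunction $U$ near $U_0$. Its only other eigenvalue below $3$ is $0$.

All these objects are bounded and holomorphic on a polydisc of uniform size. Their Taylor remainders are therefore uniform in $p$.

## 7. Stability at the crossing

Suppose the solution is Einstein with vanishing gauge field. Then $\mathcal Lv-Lv$ is a Lie derivative of the metric. So if $k\neq0$ is divergence-free and $Lk=zk$, then
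$$\langle k,\mathcal Lv\rangle_{L^2}=z\langle k,v\rangle_{L^2}.$$
Thus $z$ lies in the spectrum of $\mathcal L$. If $|z|<\frac12$, then $y_k(t)=\langle k,t^\sharp\rangle_{L^2}$ satisfies
$$y_kH=zy_k,\qquad y_k(P_0Pv)=\langle k,v\rangle_{L^2}.\tag{8}$$
The same statements hold for $\mathcal F^\flat$.

### The case $\varepsilon=0$

To compute Taylor coefficients, fix $n$ and drop $\Gamma$-invariance. Give each edge $e=\{a,\sigma a\}$ its own parameter $d_e$.

The symmetry $J_a$ fixes $K$ and negates the parameters of the edges at $a$. So $H$ has no linear terms, and no terms $d_ed_{e'}$ with $e\ne e'$. Its quadratic part is $\sum d_e^2H_e$, and $H_e$ can be computed with a single edge.

For $e=\{1,2\}$, the metric is the product of the metric $g_e$ of Lemma 5 with round spheres. Let $U_\pm$ be the eigenfunctions of that lemma. For distinct sites $b,b'\notin e$, the tensors
$$u_b\bar g_{b'},\quad u_bg_e,\quad u_bk_-,\quad U_\pm\bar g_b,\quad(\lambda_\pm-1)U_\pm g_e+\nabla^2U_\pm$$
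are divergence-free eigentensors of $L$. Their eigenvalues are, respectively,
$$0,\quad 0,\quad \tfrac83d_e^2+O(d_e^3),\quad \lambda_\pm-2,\quad\lambda_\pm-2.$$
As $d_e\to0$ they converge to a basis of $\{t:t_{aa}=0\}$; the last two converge to $u_1\bar g_2\pm u_2\bar g_1$. Let $s_e$ transpose the ends of $e$. Then (8) gives, for $a\ne b$,
$$(H_et)_{ab}=-\tfrac{16}{15}1_{a\in e}\,t_{ab}+\tfrac43\big(t_{ab}-t_{s_ea,s_eb}\big).\tag{9}$$

The same additivity holds for the scalar Laplacian. Each site lies on two edges, so
$$\lambda(d,0)=2-\tfrac{32}{15}d^2+O(d^3).$$

### The case $d=0$, $\varepsilon=\kappa$

Let $K'=\{t\in K:t_{aa}=0\}$. Write $t\in K'$ as $\sum x_b\bar g_b$, where $x_b=\sum_at_{ab}u_a$ is independent of the $b$-th sphere.

For metrics $\sum(1+x_b)\bar g_b$, the terms $\nabla^jF_{ij}$ and $V^jF_{ij}$ in (3) cancel. The linearized $Z$-equation at the origin is
$$(-\bar\Delta+2)Z=4\Pi\,\mathrm{diag}(x)\,\Pi.$$
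Hence $t^\sharp=(t,0,\Pi\,\mathrm{diag}(x)\Pi)+O(\kappa)\|t\|$.

At the metric (7) we have $P_0\mathcal L=2\kappa P_0-P_0\dot S$, an operator of norm $O(\kappa)$. On $(t,0,Z)$,
$$\dot S=2\sum_b(Z_{bb}-\kappa x_b)\bar g_b+O(\kappa^2)\|t\|.$$
So, up to an operator of norm $O(\kappa^2)$,
$$(H(0,\kappa)t)_{ab}=2\kappa t_{ab}+2\sum_{b'}\Pi_{bb'}^2(t_{ab}-t_{ab'}).\tag{10}$$

### The crossing

By holomorphy,
$$\lambda(d,\kappa)=2+2\kappa-\tfrac{32}{15}d^2+O(|d|^3+|d|\kappa).$$
So for large $p$ there is $d_*\in[\frac12\sqrt\kappa,2\sqrt\kappa]$ with
$$\lambda(d_*,\kappa)=2,\qquad\partial_d\lambda(d_*,\kappa)=-\tfrac{64}{15}d_*+O(\kappa)<0.\tag{11}$$
Let $\hat g$ be the Einstein metric at $d_*$.

**Lemma 6.** *For large $p$, the metric $\hat g$ is marginal.*

*Proof.* Lift $V_0$ horizontally. Then $\mathfrak L_{V_0}\hat g$ is the triple $(\mathfrak L_{V_0}g,\iota_{V_0}F,V_0G)$, which is bounded in $\mathcal X^0$. Put
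$$\gamma=P_0P\,\mathfrak L_{V_0}\hat g,\qquad\zeta=P_0P\,\partial_\delta\mathcal F.$$
Both are holomorphic in $(d,\varepsilon)$, and they are even in $d$ by the symmetry $J'$. So by (5),
$$\gamma=-2k_0+O(\kappa),\qquad\zeta=4k_0+O(\kappa).\tag{12}$$

Let $\pi:K\to K'$ be the projection along $\gamma$, and put $H'=\pi H|_{K'}$. We have
$$H(d_*,\kappa)=H(d_*,0)+H(0,\kappa)+O(\kappa^{3/2}).$$
By (11), the scalar terms in (9) and (10) cancel to this order. So, in operator norm on $K'=\ell^1(\Gamma\setminus\{1\})$,
$$H'=\mathcal M+O(\kappa^{3/2}),$$
where
$$(\mathcal Mt)_{ab}=\tfrac43d_*^2\sum_e(t_{ab}-t_{s_ea,s_eb})+2\sum_{b'\ne a}\Pi_{bb'}^2(t_{ab}-t_{ab'}).$$

The operator $-\mathcal M/\kappa$ generates a symmetric Markov chain on the states $x=a^{-1}b\ne1$, with total jump rate at most $C$. It jumps from $x$ to $x\sigma^{\pm1}$ at rate at least $1/C$, provided the target is not $1$. It jumps to each other state in $x\langle\alpha\rangle\cup x\langle\beta^4\rangle$ at rate at least $1/(Cp)$.

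From any state, at most two jumps of the first kind reach $\Gamma'\sigma^2$. At most two jumps of the second kind then reach any given point of that coset. So the time-one transition probability to each of these $n/4$ points is at least $1/(Cn)$. Doeblin's argument gives
$$\|e^{-s\mathcal M/\kappa}-\text{average}\|_{\ell^1\to\ell^1}\le Ce^{-c_0s},$$
with $c_0>0$ independent of $p$.

Hence the resolvent of $\mathcal M/\kappa$ is bounded on $\{\mathrm{Re}\,z\le c_0/2,\ |z|\ge c_0/4\}$. By perturbation:

$(*)$ $H'$ has exactly one eigenvalue, counted with algebraic multiplicity, in $\mathrm{Re}\,z\le c_0\kappa/2$. On the complementary spectral subspace its inverse is $O(1/\kappa)$.

Now let $k$ be an invariant divergence-free eigentensor of $L$ with eigenvalue $z\le0$. By (6), $z$ is within $\frac12$ of $-2$ or of $0$. In the first case the spectral subspace has rank one, so $k$ is a multiple of $\hat g$.

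In the second case (8) gives $y_k(\gamma)=0$. So $y_k|_{K'}$ is a left eigenvector of $H'$, and it determines $k$. The tensor $k_U$ gives such an eigenvector with $z=0$. By $(*)$, $k$ is a multiple of $k_U$. ∎

## 8. The cubic term

By Lemmas 2(i) and 6, there are Einstein metrics for all $(d,\delta)$ near $(d_*,0)$. Their first derivatives at this point are unique up to Lie derivatives. Let $\mathcal P$ be the spectral projection onto the first eigenfunction $U$, and define $c$ by
$$\mathcal P|\nabla U|^2=cU.$$
Integration by parts gives $c=\frac\lambda2\int U^3/\int U^2$. The symmetry $R$ gives $c=\partial_dc=0$ at $(d_*,0)$.

**Lemma 7.** $\partial_\delta c(d_*,0)=-\frac{24}5+O(\sqrt\kappa)$.

*Proof.* We first find a representative of the $\delta$-derivative of the metric with uniformly bounded norm.

Since the Einstein family exists, $\partial_\delta\mathcal F$ is a Lie derivative plus an element of the range of $\mathcal L$. So $y_{k_U}(\zeta)=0$. By (12), $\pi\zeta=O(\kappa)$. By $(*)$, there is $t'\in K'$ with $\|t'\|\le C$ and $H't'=-\pi\zeta$. Thus
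$$Ht'+\zeta=\mu\gamma,\qquad\mu=-2+O(\sqrt\kappa),$$
where $\mu$ is read off from the diagonal entries.

Inverting $\mathcal L$ on $\ker P$ now gives a $J$-invariant $v'$, bounded in $\mathcal X^2$, with
$$\mathcal Lv'+\partial_\delta\mathcal F=\mu\,\mathfrak L_{V_0}\hat g.$$
At the origin, the first components of both source terms lie in $K$. So the first component of $v'$ is $t'+O(\sqrt\kappa)$.

Let $X$ be the variation of $\hat V$ in the direction $(\partial_\delta,v')$. Write $\bar t=\sum_bt_{ab}$ for $t\in K$. At the origin, the variation of $V$ with respect to $h$ is $\frac12\bar\nabla\mathrm{tr}\,h-\mathrm{div}\,h$. Together with (5), this shows that the horizontal part of $X$ is $(1+\bar t')V_0+O(\sqrt\kappa)$.

The variation of $2(\mathrm{Ric}-\hat g)$ in this direction is $\mathfrak L_{\mu V_0-X}\hat g$. The linearized Bianchi identity and Lemma 4 give
$$\mu V_0-X=s\nabla U,\qquad s=-3-\bar t'+O(\sqrt\kappa).$$
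The variation of $2(\mathrm{Ric}-\hat g)$ in the direction $U\hat g$ is $-(N-2)\nabla^2U$. Therefore
$$\dot v=v'+\frac{2s}{N-2}U\hat g$$
solves the linearized Einstein equation. It is the derivative of the Einstein family up to a Lie derivative, which does not affect $c$.

Since $N=(2+\kappa)n$, the first component of $\dot v$ is $\dot h=t+O(\sqrt\kappa)$ in $\|\cdot\|_0$, where
$$t\in K',\qquad\|t\|\le C,\qquad\bar t=\bar t'+s+O(\kappa)=-3+O(\sqrt\kappa).$$
By (2) and the conformal change formula, the variation of $-\Delta$ is
$$\mathcal A=\dot h^{ij}\bar\nabla_i\bar\nabla_j-X-s\nabla U=\dot h^{ij}\bar\nabla_i\bar\nabla_j-\mu V_0.$$

Let $\mathcal R$ be the reduced resolvent of $-\Delta$ at $2$. Since $c=0$, first-order perturbation theory gives
$$\dot c\,U=\mathcal P\Big(2\langle\nabla U,\nabla\dot U\rangle-\dot h(\nabla U,\nabla U)-\mathcal A\mathcal R|\nabla U|^2\Big),\qquad\dot U=-\mathcal R\mathcal AU.$$
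By (N1)–(N4), we may evaluate this on $(B,\bar g)$ with $U=U_0$ and $\dot h=t$, at the cost of an error $O(\sqrt\kappa)$. There
$$|\nabla U|^2=\sum(1-u_a^2),\qquad\mathcal R|\nabla U|^2=-\tfrac14\sum(1+u_a^2).$$

*The terms in $\mu$.* Here $\dot U=-\frac\mu4\sum(1+u_a^2)$, and the bracket equals $-\frac32\mu\sum u_a(1-u_a^2)$. Its projection is $-\frac35\mu U_0$.

*The terms in $t$.* Here $\dot U=\sum t_{ab}u_au_b$. The last term in the bracket projects to zero. The first two give
$$\sum t_{ab}\big(u_a(1-u_b^2)+2u_b(1-u_a^2)\big),$$
whose projection is $2\bar t\,U_0$.

Thus $\dot c=-\frac35\mu+2\bar t+O(\sqrt\kappa)=\frac65-6+O(\sqrt\kappa)$. ∎

*Proof of Proposition 3.* Fix $p$ large. By (11), the set $\{\lambda=2\}$ near $(d_*,0)$ is a curve $d=d(\delta)$, and $\lambda<2$ on one side of it. By Lemma 6 and continuity of the spectrum, the metrics on this curve are marginal for small $\delta$. By Lemma 7, $\int U^3\ne0$ on the curve for small $\delta\ne0$. This proves Proposition 3 and completes the proof of Theorem 1. ∎
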